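\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conv}[thm]{Convention}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{obs}[thm]{Observation}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Contact processes and Schottky sets]{Contact processes and Schottky sets: Weak survival and critical behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the contact process on acylindrically hyperbolic groups. We prove that each of their Cayley graphs has a weak survival phase, in which the infection may last forever but leaves every finite set. We also show that the expected number of infected sites is purely exponential in time, and we determine the survival probability up to constants, uniformly across the first critical point. The proofs adapt the pivoting technique for random walks.

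\medskip
\noindent{\bf MSC classes:} 20F67, 60K35, 82C22
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Let $G$ be a group with a finite symmetric generating set $S$. The \emph{contact process} with infection rate $\lambda>0$ is a Markov process $(\xi_t)_{t\ge0}$ on the subsets of the Cayley graph of $(G,S)$: each infected site recovers at rate $1$ and infects each of its neighbors at rate $\lambda$. We start from $\xi_0=\{id\}$. The process \emph{survives globally} if $\xi_t\neq\emptyset$ for all $t$, and \emph{survives locally} if $id\in\xi_t$ for an unbounded set of times. This leads to two thresholds $\lambda_g\le\lambda_\ell$:
\[
\lambda_g:=\inf\{\lambda:\Prob_\lambda(\textrm{global survival})>0\},\qquad
\lambda_\ell:=\inf\{\lambda:\Prob_\lambda(\textrm{local survival})>0\}.
\]
The interval $(\lambda_g,\lambda_\ell)$ is called the \emph{weak survival phase}.

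\begin{conv}\label{conv:main}
In this paper:
\begin{itemize}
\item $G$ is a finitely generated acylindrically hyperbolic group, and
\item $S$ is an arbitrary finite symmetric generating set of $G$ with $id\notin S$.
\end{itemize}
\end{conv}

The definition is recalled in Subsection \ref{subsection:acyl}. Examples include non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed surfaces of positive genus, $\operatorname{Out}(F_n)$ for $n\ge2$, and non-cyclic directly indecomposable right-angled Artin groups; see \cite{Osi16}.

Our first result is that the two thresholds always differ in this setting.

\begin{theorem}[Weak survival]\label{thm:weak}
Let $(G,S)$ be as in Convention \ref{conv:main}. Then $\lambda_g<\lambda_\ell$. More precisely, there exist $\lambda_*>\lambda_g$ and $v>0$ such that the following holds for each $\lambda\le\lambda_*$. Almost surely, $\xi_t$ is disjoint from the ball of radius $vt$ about $id$ for all large $t$.
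\end{theorem}

On $\mathbb{Z}^d$ the thresholds coincide, by the work of Bezuidenhout and Grimmett \cite{BG90}. Pemantle discovered the weak survival phase on regular trees of degree at least $4$ \cite{Pem92}, and degree $3$ was settled by Liggett \cite{Lig96} and Stacey \cite{Sta96}. Whether the phase exists on every non-amenable Cayley graph is a long-standing question; see \cite{Lyo00}, \cite{PS01} and \cite{Lal06} for discussion. Schonmann answered it for graphs whose isoperimetric constant is large compared with the degree \cite{Sch01}. As far as we know, the question was open even for general Cayley graphs of closed surface groups. Theorem \ref{thm:weak} answers it for all acylindrically hyperbolic groups, with no condition on the generating set. It does not cover all non-amenable groups: for instance, we say nothing about $F_2\times\mathbb{Z}$.

The parallel inequality $p_c<p_u$ for Bernoulli percolation was proved by Hutchcroft for hyperbolic graphs \cite{Hut19}, and by Choi and Seo for acylindrically hyperbolic groups \cite{CS25}. As in these works, we compare the $\ell^1$-norm of a two-point function with its norm as an operator on $\ell^2(G)$. Let $T_t(x):=\Prob_\lambda(x\in\xi_t)$, let $\|T_t\|$ be the norm of convolution by $T_t$ on $\ell^2(G)$, and let
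\[
r=r(\lambda):=\lim_{t\to\infty}\frac1t\log\E_\lambda[\#\xi_t].
\]

\begin{theorem}\label{thm:gap}
Let $(G,S)$ be as in Convention \ref{conv:main} and let $\Lambda\subseteq(0,\infty)$ be a compact interval. Then there exist $C,c>0$ such that for each $\lambda\in\Lambda$ and $t\ge0$ we have
\[
e^{rt}\le\E_\lambda[\#\xi_t]\le Ce^{rt}\qquad\textrm{and}\qquad\|T_t\|\le Ce^{(r-c)t}.
\]
\end{theorem}

On regular trees, the first estimate goes back to Morrow, Schinazi and Zhang \cite{MSZ94}. Swart studied the growth rate on general groups, and used it to prove that the critical process dies out on non-amenable ones \cite{Swa09}. Theorem \ref{thm:gap} excludes subexponential corrections to the growth, and it provides a spectral gap at every infection rate.

We next describe the transition at $\lambda_g$. Below, $\asymp$ means that the ratio of the two sides stays between two positive constants.

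\begin{theorem}[Mean-field behavior]\label{thm:critical}
Let $(G,S)$ be as in Convention \ref{conv:main}. Then $r(\lambda)$ is strictly increasing, is bi-Lipschitz on compact intervals, and vanishes at $\lambda_g$. Moreover,
\[
\Prob_\lambda(\xi_t\ne\emptyset)\asymp\Big(1+\int_0^te^{-r(\lambda)u}\,du\Big)^{-1}
\]
uniformly for $t\ge0$ and for $\lambda$ in a compact subinterval of $(0,\infty)$. In particular:
\begin{enumerate}
\item $\Prob_{\lambda_g}(\xi_t\neq\emptyset)\asymp1/t$ as $t\to\infty$;
\item $\Prob_\lambda(\textrm{global survival})\asymp\lambda-\lambda_g$ as $\lambda\downarrow\lambda_g$;
\item $\int_0^\infty\E_\lambda[\#\xi_t]\,dt\asymp(\lambda_g-\lambda)^{-1}$ as $\lambda\uparrow\lambda_g$.
\end{enumerate}
\end{theorem}

Items (2) and (3) were known on regular trees and on highly non-amenable graphs by way of the triangle condition (\cite{Wu95}, \cite{BW98}, \cite{Sch98}, \cite{Sch01}). For the spread-out contact process in high dimensions, Item (1) is contained in \cite{HH13}. Our proof does not pass through the triangle condition.

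The method comes from random walks. In Gou\"ezel's pivoting technique \cite{Gou22}, as developed by Choi \cite{Cho22} for translation lengths and random subgroups, one splits off from the step distribution a small multiple of a measure on a Schottky set (cf.\ \cite{BMSS23}). Whatever the past and the future of the walk are, most Schottky steps put them in general position. For the contact process, the past and the future are finite sets of uncontrolled size rather than single points. We therefore need the following form of the Schottky property.

\begin{theorem}\label{thm:Schottky}
Let $G$ be as in Convention \ref{conv:main} and let $0<\epsilon<1$. Then there exists a finitely supported probability measure $\sigma$ on $G\setminus\{id\}$ such that $\|\sigma\|\le\epsilon$ and
\begin{equation}\label{eqn:Schottky}
\sum_{f\in G}\sigma(f)\cdot\#\big\{(a,b)\in A\times B:A\cap afb^{-1}B\neq\emptyset\big\}\le\epsilon\cdot\#A\cdot\#B
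\end{equation}
for all finite subsets $A,B\subseteq G$.
\end{theorem}

We call such a $\sigma$ an \emph{$\epsilon$-Schottky measure}. Theorem \ref{thm:Schottky} is a close relative of the supporting hyperplane theorems of \cite{Hut19} and \cite{CS25}, which descend from the magic lemma of Benjamini and Schramm \cite{BS01}. We give a direct proof, based on a count of branch points in the spirit of Burton and Keane \cite{BK89}. The other three theorems use no property of $G$ besides Theorem \ref{thm:Schottky}.

\subsection{Structure of the paper}

Section \ref{section:prelim} collects standard facts about acylindrical actions and the contact process. Theorem \ref{thm:Schottky} is proved in Section \ref{section:Schottky}; the later sections use only its statement.

In Section \ref{section:pivot}, we locate Schottky steps in the graphical representation and define pivotal times. The main estimate is Proposition \ref{prop:pivot}, from which we deduce Theorem \ref{thm:gap}. The same estimate leads to Theorem \ref{thm:critical} in Section \ref{section:critical}. We conclude with the proof of Theorem \ref{thm:weak} in Section \ref{section:weak}.

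\section{Preliminaries}\label{section:prelim}

For a summable function $\phi:G\to[0,\infty)$, we denote by $\|\phi\|$ the norm of the operator $\psi\mapsto\psi*\phi$ on $\ell^2(G)$, where $(\psi*\phi)(z)=\sum_x\psi(x)\phi(x^{-1}z)$. This norm is monotone in $\phi$, is submultiplicative under convolution, and is at most $\|\phi\|_1$. For finite $A,V\subseteq G$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn:CS}
\sum_{a\in A}\sum_{g\in G}\phi(g)1_V(ag)=\langle1_A*\phi,1_V\rangle\le\|\phi\|\sqrt{\#A\cdot\#V}.
\end{equation}

\subsection{Acylindrical actions}\label{subsection:acyl}

In a metric space $(X,d)$, we write $(y,z)_w:=\frac12\big(d(w,y)+d(w,z)-d(y,z)\big)$. Expanding both sides shows that, for any four points,
\begin{equation}\label{eqn:base}
(y,z)_o=d(o,w)+(y,z)_w-(o,y)_w-(o,z)_w.
\end{equation}
In particular, $(y,w)_o=d(o,w)-(o,y)_w$. A geodesic space $X$ is \emph{$\delta$-hyperbolic} if
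\begin{equation}\label{eqn:hyp}
(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta\qquad(x,y,z,w\in X).
\end{equation}

\begin{definition}
An isometric action of $G$ on $X$ is \emph{acylindrical} if for each $K>0$ there exist $R,N_0>0$ such that, whenever $d(y,z)\ge R$, at most $N_0$ elements of $G$ move both $y$ and $z$ by at most $K$. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a $\delta$-hyperbolic space.
\end{definition}

We fix such an action of $G$ and a basepoint $o\in X$. By \cite[Theorem 1.1]{Osi16}, $G$ contains infinitely many loxodromic elements whose pairs of fixed points on $\partial X$ are pairwise disjoint. Sequences converging to distinct boundary points have bounded Gromov products. Hence:

\begin{lem}\label{lem:independent}
For each integer $N\ge2$ there exists $K>0$ with the following property. For each $L>0$ there is a set $F\subseteq G$ of cardinality $N$ such that $F^{\pm}:=F\cup F^{-1}$ has cardinality $2N$ and
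\[
d(o,so)>L,\qquad(so,s'o)_o\le K\qquad\textrm{for all distinct }s,s'\in F^\pm.
\]
\end{lem}

Indeed, one takes high powers of $N$ such loxodromic elements. By the ping-pong lemma, $G$ also contains a non-abelian free group and is thus non-amenable. Kesten's theorem \cite{Kes59} then says that the uniform measure on $S$ has norm less than $1$. Its convolution powers give:

\begin{lem}\label{lem:Kesten}
For each $\eta>0$ there exists a finitely supported symmetric probability measure $\nu$ on $G$ with $\|\nu\|\le\eta$.
\end{lem}

\subsection{Contact process}\label{subsection:contact}

We use the graphical representation; see \cite[Part I, Section 1]{Lig99} for the standard facts in this subsection. Each site $x\in G$ carries a Poisson clock of rate $1$, whose rings are \emph{recovery marks}. Each ordered pair $(x,xs)$ with $s\in S$ carries a Poisson clock of rate $\lambda$, whose rings are \emph{arrows} from $x$ to $xs$. All clocks are independent, and their law is invariant under left multiplication and time shifts. A clock is \emph{attached} to $W\subseteq G$ if it belongs to a site of $W$ or to a pair with at least one site in $W$.

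An \emph{infection path} is a right-continuous map $\pi:[s,t]\to G$ with finitely many jumps, which jumps only along arrows and meets no recovery mark. We write $(x,s)\to(y,t)$ if there is such a path with $\pi(s)=x$ and $\pi(t)=y$. For finite $A\subseteq G$, the process started from $A$ is
\[
\xi_t^A:=\{y:(x,0)\to(y,t)\textrm{ for some }x\in A\},
\]
and $\xi_t=\xi_t^{\{id\}}$. By time reversal, the set $\{x:(x,0)\to(id,t)\}$ has the same law as $\xi_t$.

We write $M(t)=M_\lambda(t):=\E_\lambda[\#\xi_t]=\|T_t\|_1$. Comparison with a branching process shows that $\#\xi_t^A$ has finite moments of all orders and that $e^{-t}\le M(t)\le e^{(\lambda\#S-1)t}$. Cutting a path at time $s$ gives
\begin{equation}\label{eqn:submult}
T_{s+t}\le T_s*T_t,\qquad M(s+t)\le M(s)M(t).
\end{equation}
By Fekete's lemma, the limit $r(\lambda)$ exists and
\begin{equation}\label{eqn:Fekete}
M(t)\ge e^{rt}\quad(t\ge0),\qquad-1\le r\le\lambda\#S-1.
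\end{equation}

For $\lambda<\lambda'$, we couple the two processes by adding extra arrows at rate $\lambda'-\lambda$. Splitting a path at its first extra arrow and taking a union bound, we get
\begin{equation}\label{eqn:sprinkle}
M_\lambda(t)\le M_{\lambda'}(t)\le M_\lambda(t)+(\lambda'-\lambda)\,\#S\int_0^tM_\lambda(u)M_{\lambda'}(t-u)\,du.
\end{equation}
Finally, $0<\lambda_g<\infty$. The lower bound follows from the bound on $M(t)$. The upper bound holds because the Cayley graph contains a copy of $\mathbb Z$, on which the process survives for large $\lambda$ \cite{Har74}.

\section{Schottky measures}\label{section:Schottky}

The goal of this section is Theorem \ref{thm:Schottky}. Fix an integer $N\ge2$, let $K$ be as in Lemma \ref{lem:independent}, and define:
\begin{itemize}
\item $K_1:=K+2\delta$ and $K_2:=4K_1+4\delta+2$;
\item $R$ and $N_0$ to be the acylindricity constants for $2K_2$;
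\item $D:=\max\{R,3K_1+\delta+1\}$ and $D':=D-2K_1\ge K_1+\delta+1$.
\end{itemize}
Let $F$ be given by Lemma \ref{lem:independent} with $L=2D$. For $s\in F^\pm$, let $q_s$ be the point at distance $D$ from $o$ on a fixed geodesic $[o,so]$.

\subsection{Shadows and branch points}

The \emph{shadow} of $s\in F^\pm$ is
\[
\mathcal O(s):=\{y\in X:(y,so)_o>D\}.
\]

\begin{obs}\label{obs:pingpong}
If $y\notin\mathcal O(s^{-1})$, then $sy\in\mathcal O(s)$.
\end{obs}

This holds because $(sy,so)_o=d(o,so)-(y,s^{-1}o)_o>2D-D$.

\begin{definition}
Let $A\subseteq G$ be finite. An element $x\in G$ is a \emph{branch point} of $A$ if $Ao$ meets $x\mathcal O(s)$ for at least three elements $s\in F^\pm$.
\end{definition}

A finite subtree of a tree has fewer branch points than leaves. Acylindricity provides a coarse version of this fact.

\begin{prop}\label{prop:branch}
There exists $C_1=C_1(N)\ge1$ such that each finite set $A\subseteq G$ has at most $C_1\cdot\#A$ branch points.
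\end{prop}

\begin{proof}
For an integer $k\ge0$, let $V_k$ be the set of branch points $x$ with $k\le d(o,xo)<k+1$. Fix $x\in V_k$. By Inequality \ref{eqn:hyp}, at most one $s\in F^\pm$ satisfies $(o,xso)_{xo}>K+\delta$. We can therefore choose distinct $s_1(x),s_2(x)\in F^\pm$ and points $y_1(x),y_2(x)$ such that
\[
(o,xs_io)_{xo}\le K+\delta,\qquad y_i\in Ao\cap x\mathcal O(s_i)\qquad(i=1,2).
\]
Let $u_i=u_i(x):=xq_{s_i}$.

Since $(y_i,xs_io)_{xo}>D>K_1$ and $(xs_1o,xs_2o)_{xo}\le K$, Inequality \ref{eqn:hyp} gives
\[
(o,y_i)_{xo}\le K_1,\qquad(y_1,y_2)_{xo}\le K_1,\qquad(u_i,y_i)_{xo}\ge D-\delta.
\]
Moreover, $u_i$ lies on a geodesic from $xo$ to $xs_io$, so $(o,u_i)_{xo}\le(o,xs_io)_{xo}\le K+\delta$. Changing the basepoint by means of Equation \ref{eqn:base}, we obtain
\begin{gather}
k-2K_1\le(y_1,y_2)_o<k+K_1+1,\label{eqn:pair}\\
(xo,y_i)_o\ge k-K_1,\qquad(y_i,y_i)_o\ge(u_i,y_i)_o\ge k+D'.\label{eqn:deep}
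\end{gather}

We say that distinct $x,x'\in V_k$ are in \emph{conflict} if $(y_i(x),y_j(x'))_o\ge k+D'$ for some $i,j\in\{1,2\}$.

\begin{claim}\label{claim:conflict}
Each $x\in V_k$ is in conflict with at most $4NN_0$ elements.
\end{claim}

Suppose that $x$ and $x'$ are in conflict through the indices $i$ and $j$. Display \ref{eqn:deep} and two applications of Inequality \ref{eqn:hyp} give
\[
(xo,x'o)_o\ge k-K_1-2\delta,\qquad(u_i(x),u_j(x'))_o\ge k+D'-2\delta.
\]
The points $xo,x'o$ are within $k+1$ of $o$, and $u_i(x),u_j(x')$ are within $k+1+D$ of $o$. It follows that
\[
d(xo,x'o)\le K_2,\qquad d\big(u_i(x),x'q_s\big)\le K_2\qquad\textrm{for }s=s_j(x').
\]
Now fix $x$, $i$ and $s$. If $x'$ and $x''$ both satisfy the last display, then $x'^{-1}x''$ moves both $o$ and $q_s$ by at most $2K_2$. As $d(o,q_s)=D\ge R$, there are at most $N_0$ possibilities for $x'$. There are $2$ choices of $i$ and $2N$ choices of $s$, which proves Claim \ref{claim:conflict}.

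Next, call $Y\subseteq Ao$ \emph{$t$-separated} if $(y,y')_o<t$ for all distinct $y,y'\in Y$. Let $\mathcal N(t)$ be the largest cardinality of a $t$-separated subset of $Ao$. The function $\mathcal N$ is non-decreasing and is at most $\#A$. Put $t_k:=k-2K_1-2\delta$.

\begin{claim}\label{claim:net}
If $W\subseteq V_k$ is finite and contains no pair in conflict, then $\#W\le\mathcal N(k+D')-\mathcal N(t_k)$.
\end{claim}

Take a $t_k$-separated set $Y$ of cardinality $\mathcal N(t_k)$. We say that $z\in Y$ \emph{covers} a point $y$ if $(y,z)_o\ge k+D'$. Suppose that, for some $x\in W$, the points $y_1(x)$ and $y_2(x)$ are covered by $z_1$ and $z_2$, respectively. The lower bound in Display \ref{eqn:pair} implies $(z_1,z_2)_o\ge t_k$, so $z_1=z_2$. But then $(y_1,y_2)_o\ge k+D'-\delta\ge k+K_1+1$, contradicting the upper bound in Display \ref{eqn:pair}.

Hence, for each $x\in W$, we can select an uncovered point among $y_1(x)$ and $y_2(x)$. By Display \ref{eqn:deep}, a selected point would cover itself if it belonged to $Y$, and two elements of $W$ with the same selected point would be in conflict. We have thus found $\#W$ distinct points outside $Y$. Together with $Y$ they form a $(k+D')$-separated set. Claim \ref{claim:net} follows.

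By Claim \ref{claim:net}, there is a finite maximal conflict-free set $W\subseteq V_k$. By Claim \ref{claim:conflict}, we have $\#V_k\le(4NN_0+1)\#W$. Let $m:=\lceil D+2\delta\rceil$, so that $k+D'\le t_{k+m}$. Then
\[
\sum_{k\ge0}\#V_k\le(4NN_0+1)\sum_{k\ge0}\big(\mathcal N(t_{k+m})-\mathcal N(t_k)\big)\le(4NN_0+1)\,m\cdot\#A.\qedhere
\]
\end{proof}

\subsection{Construction of the measure}

A random step with small operator norm takes most points of $A$ to elements that are not branch points. From there, most directions in $F$ lead away from the whole of $A$.

\begin{proof}[Proof of Theorem \ref{thm:Schottky}]
Take $N\ge16/\epsilon$, and let $F$ and $C_1$ be as above. By Lemma \ref{lem:Kesten}, choose a finitely supported symmetric probability measure $\nu$ with $\|\nu\|\le\epsilon/(8\sqrt{C_1})$. Let $g$ and $g'$ have law $\nu$, let $s$ be uniform on $F$, all independent, and let $\sigma_0$ be the law of $f:=gsg'^{-1}$. Then $\|\sigma_0\|\le\|\nu\|\le\epsilon/8$.

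Let $A$ and $B$ be non-empty finite sets, and pick $a\in A$ and $b\in B$ uniformly and independently of everything else. By Inequality \ref{eqn:CS} and Proposition \ref{prop:branch}, $x:=ag$ is a branch point of $A$ with probability at most $\|\nu\|\sqrt{C_1}\le\epsilon/8$. The same holds for $x':=bg'$ and $B$. If neither is a branch point, then all but at most $4$ choices of $s\in F$ satisfy
\[
x^{-1}Ao\cap\mathcal O(s)=\emptyset\qquad\textrm{and}\qquad x'^{-1}Bo\cap\mathcal O(s^{-1})=\emptyset.
\]
For such a choice, Observation \ref{obs:pingpong} gives $sx'^{-1}Bo\subseteq\mathcal O(s)$. Hence $A$ is disjoint from $xsx'^{-1}B=afb^{-1}B$. In conclusion,
\[
\Prob\big(A\cap afb^{-1}B\neq\emptyset\big)\le\frac\epsilon8+\frac\epsilon8+\frac4N\le\frac\epsilon2.
\]
Finally, $\sigma_0(id)\le\|\sigma_0\|\le1/2$. Removing this atom and normalizing at most doubles both bounds, and yields the desired $\sigma$.
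\end{proof}

\section{Pivoting for the contact process}\label{section:pivot}

From now on, we fix $\Lambda=[\lambda_-,\lambda_+]\subseteq(0,\infty)$ and assume $\lambda\in\Lambda$. All constants may depend on $G$, $S$ and $\Lambda$, but not on $\lambda$. We set
\[
\kappa:=1+e^{\lambda_+\#S},
\]
so that $1+M(1)\le\kappa$ and $e^r\le\kappa$.

\subsection{Schottky times and pivotal times}\label{subsection:pivotal}

Fix an $\epsilon$-Schottky measure $\sigma$. We first realize a small multiple of $\sigma$ inside the graphical representation.

For each $f\in\supp\sigma$, choose a geodesic $id=w_0,w_1,\dots,w_k=f$ in the Cayley graph, and let $W_f:=\{w_0,\dots,w_k\}$. Note that $k\ge1$. Divide $(0,1]$ into consecutive intervals $I_0,\dots,I_{k+1}$ of equal length. Let $E_f^0$ be the event that, during $(0,1]$, the clocks attached to $W_f$ have exactly the following rings:
\begin{itemize}
\item one recovery mark at each of $w_1,\dots,w_k$ during $I_0$;
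\item one arrow from $w_{i-1}$ to $w_i$ during $I_i$, for each $i=1,\dots,k$;
\item one recovery mark at each of $w_0,\dots,w_{k-1}$ during $I_{k+1}$.
\end{itemize}
The probability of $E_f^0$ is positive and continuous in $\lambda$. Hence there exists $p=p(\sigma)>0$ such that $\Prob_\lambda(E_f^0)\ge p$ for all $f\in\supp\sigma$ and $\lambda\in\Lambda$. By confining the first arrow to a suitable subinterval of $I_1$, we obtain an event $E_f\subseteq E_f^0$, depending on the same clocks, with
\[
\Prob_\lambda(E_f)=p\,\sigma(f).
\]
We write $E_f(x,s)$ for the translate of this event by $x\in G$ and by time $s$.

\begin{obs}\label{obs:planted}
On $E_f(x,s)$, exactly one infection path defined on $[s,s+1]$ visits $xW_f$. This path goes from $(x,s)$ to $(xf,s+1)$ and uses at least one arrow.
\end{obs}

Indeed, no arrow enters or leaves $xW_f$, so a path that visits this set stays in it throughout $[s,s+1]$. The recovery marks force it to start at $x$ and to end at $xf$, and then it has to follow all $k$ arrows.

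\begin{definition}
An integer $s\ge0$ is a \emph{Schottky time} of an infection path $\pi$ if $\pi$ is defined on $[s,s+1]$, the element $f:=\pi(s)^{-1}\pi(s+1)$ lies in $\supp\sigma$, and $E_f(\pi(s),s)$ occurs.

Let $A\subseteq G$ be finite and let $z\in\xi_t^A$. We say that $s$ is a \emph{pivotal time for $(A;z,t)$} if all infection paths from $A\times\{0\}$ to $(z,t)$ coincide on $[s,s+1]$ and have $s$ as a Schottky time. Their common position at time $s$ is called the \emph{pivot}.
\end{definition}

The next estimate says that Schottky times are pivotal on average. The only dependence on $\sigma$ is through the factor $p$ and the error term $\epsilon$.

\begin{prop}\label{prop:pivot}
Let $A'\subseteq A$ be finite subsets of $G$ and let $t\ge0$. Then the expected number of $z\in G$ such that $0$ is a pivotal time for $(A;z,t+1)$ with pivot in $A'$ is at least
\[
p\,M(t)\,\big(\#A'-\epsilon\kappa\,\#A\big).
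\]
\end{prop}

\begin{proof}
For $z\in G$, let $B_z:=\{y:(y,1)\to(z,t+1)\}$. This set is independent of the clocks in $(0,1]$, and $z^{-1}B_z$ has the law of $\xi_t$. For $x\in A'$ and $f\in\supp\sigma$, let $A_{x,f}$ be the set of sites reached at time $1$ by infection paths that start in $A\times\{0\}$ and avoid $xW_f$. It is determined by the clocks that are not attached to $xW_f$. Therefore $E_f(x,0)$, $A_{x,f}$ and $B_z$ are independent. Consider
\[
\mathcal E(x,f,z):=E_f(x,0)\cap\{xf\in B_z\}\cap\{A_{x,f}\cap B_z=\emptyset\}.
\]
On this event, Observation \ref{obs:planted} shows that $z\in\xi^A_{t+1}$, and that every infection path from $A\times\{0\}$ to $(z,t+1)$ begins with the unique path from $(x,0)$ to $(xf,1)$. Hence $0$ is a pivotal time with pivot $x$. In particular, for fixed $z$, the events $\mathcal E(x,f,z)$ are disjoint as $(x,f)$ varies.

Let $A^+:=A\cup\xi_1^A$. Then $A_{x,f}\subseteq A^+$ and $\E[\#A^+]\le\kappa\#A$. Let $B$ be a copy of $\xi_t$ that is independent of $A^+$. We have
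\[
\Prob\big(\mathcal E(x,f,z)\big)=p\sigma(f)\,\Prob\big(xf\in B_z,\ A_{x,f}\cap B_z=\emptyset\big)\ge p\sigma(f)\,\Prob\big(xf\in zB,\ A^+\cap zB=\emptyset\big).
\]
We substitute $z=xfb^{-1}$ and sum over $x$, $f$ and $b$. The expectation in the statement is then at least
\[
p\,\E\Big[\sum_f\sigma(f)\cdot\#\big\{(x,b)\in A'\times B:A^+\cap xfb^{-1}B=\emptyset\big\}\Big].
\]
Since $A'\subseteq A^+$, Inequality \ref{eqn:Schottky} for $A^+$ and $B$ bounds this from below by
\[
p\,\E\big[\#A'\cdot\#B-\epsilon\,\#A^+\cdot\#B\big]\ge p\,M(t)\big(\#A'-\epsilon\kappa\#A\big).\qedhere
\]
\end{proof}

The infection paths from $(id,0)$ to $(z,n)$ restrict on $[s,n]$ to exactly the infection paths from $\xi_s\times\{s\}$ to $(z,n)$. Conditioning on the clocks up to time $s$ and applying Proposition \ref{prop:pivot} to $A=\xi_s$, we obtain the following.

\begin{cor}\label{cor:pivot}
Let $0\le s<n$ be integers, and let $\xi_s'\subseteq\xi_s$ be determined by the clocks up to time $s$. Then the expected number of $z$ such that $s$ is a pivotal time for $(\{id\};z,n)$ with pivot in $\xi_s'$ is at least
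\[
p\,M(n-s-1)\big(\E[\#\xi_s']-\epsilon\kappa M(s)\big).
\]
\end{cor}

\subsection{Purely exponential growth}\label{subsection:growth}

We will use two Schottky measures. The first one, denoted by $\sigma_1$, has $\epsilon=1/(2\kappa)$. Let $p_1:=p(\sigma_1)$.

\begin{prop}\label{prop:pure}
For $C_0:=2\kappa/p_1$ and for all $t\ge0$, we have $e^{rt}\le M(t)\le C_0e^{rt}$.
\end{prop}

\begin{proof}
The lower bound is in Display \ref{eqn:Fekete}. Proposition \ref{prop:pivot} with $A'=A$ gives $\E[\#\xi^A_{t+1}]\ge\frac12p_1M(t)\#A$ for every finite $A$. By the Markov property,
\[
M\big(j(t+1)\big)\ge\Big(\frac{p_1}2M(t)\Big)^j\qquad(j\ge1).
\]
Taking $j$-th roots and letting $j\to\infty$, we get $\frac12p_1M(t)\le e^{r(t+1)}\le\kappa e^{rt}$.
\end{proof}

\subsection{The first Schottky time and the spectral gap}\label{subsection:gap}

Now that $C_0$ is fixed, we choose the second Schottky measure. In this subsection, $\sigma$ is an $\epsilon$-Schottky measure for
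\[
\epsilon:=\frac1{8\kappa C_0^2},
\]
and $p=p(\sigma)$. Schottky times and pivotal times refer to this measure.

For an integer $n\ge0$, we call $x\in\xi_n$ \emph{plain at time $n$} if no infection path from $(id,0)$ to $(x,n)$ has a Schottky time. This depends only on the clocks up to time $n$. We define
\[
U_n(x):=\Prob\big(x\in\xi_n\textrm{ and $x$ is plain at time }n\big),\qquad u_n:=e^{-rn}\|U_n\|_1.
\]
Note that $u_0=1$. We will decompose infection paths at the first Schottky time, once for an upper bound and once for a lower bound. The comparison of the two is reminiscent of Kesten's pattern theorem \cite{Kes63}.

\begin{lem}\label{lem:upper}
For each $n\ge1$ we have
\[
T_n\le U_n+p\sum_{s=0}^{n-1}U_s*\sigma*T_{n-s-1}.
\]
\end{lem}

\begin{proof}
Suppose that $z\in\xi_n$ is not plain. Let $s$ be the smallest Schottky time among all infection paths from $(id,0)$ to $(z,n)$. Let $\pi$ be a path that realizes it, with $\pi(s)=x$ and $\pi(s+1)=xf$. Then $x$ is plain at time $s$. Otherwise, we could replace the part of $\pi$ before time $s$ and obtain a smaller Schottky time.

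Thus $x$ is plain at time $s$, the event $E_f(x,s)$ occurs, and $(xf,s+1)\to(z,n)$. These three events concern disjoint time intervals, so their joint probability is $U_s(x)\cdot p\sigma(f)\cdot T_{n-s-1}((xf)^{-1}z)$. It remains to sum over $s$, $x$ and $f$.
\end{proof}

\begin{lem}\label{lem:lower}
Let $n\ge1$ and suppose that $u_s\ge1/2$ for all $0\le s<n$. Then
\[
pe^{-r}\sum_{s=0}^{n-1}u_s\le2C_0.
\]
\end{lem}

\begin{proof}
For each $z\in\xi_n$, at most one pivotal time for $(\{id\};z,n)$ has a plain pivot. Indeed, if $s<s'$ are both pivotal, then any infection path to $(z,n)$ passes through the pivot at time $s'$ after having the Schottky time $s$. So the later pivot is not plain.

We apply Corollary \ref{cor:pivot} to the set of plain sites at time $s$, and sum over $s$. This gives
\[
M(n)\ge p\sum_{s=0}^{n-1}M(n-s-1)\big(\|U_s\|_1-\epsilon\kappa M(s)\big).
\]
By Proposition \ref{prop:pure} and the assumption on $u_s$, the last factor is at least $e^{rs}(u_s-\epsilon\kappa C_0)\ge e^{rs}u_s/2$. We also have $M(n-s-1)\ge e^{r(n-s-1)}$ and $M(n)\le C_0e^{rn}$. The conclusion follows after division by $e^{rn}$.
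\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The first estimate is Proposition \ref{prop:pure}. For the second, note that any $n$ as in Lemma \ref{lem:lower} satisfies $n\le n_0:=4\kappa C_0/p$. Hence there is a smallest integer $n$ with $u_n<1/2$, and $1\le n\le n_0$. Lemma \ref{lem:lower} applies to this $n$.

We take operator norms in Lemma \ref{lem:upper}, bounding the norm of each factor other than $\sigma$ by its $\ell^1$-norm:
\[
e^{-rn}\|T_n\|\le u_n+\Big(pe^{-r}\sum_{s=0}^{n-1}u_s\Big)\|\sigma\|\,C_0\le\frac12+2C_0^2\epsilon\le\frac34.
\]
Now write $t=jn+t'$ with $0\le t'<n$. By Display \ref{eqn:submult},
\[
e^{-rt}\|T_t\|\le\Big(\frac34\Big)^jC_0\le\frac43C_0\Big(\frac34\Big)^{t/n_0}.
\]
Since $C_0$ and $n_0$ do not depend on $\lambda\in\Lambda$, the proof is complete.
\end{proof}

\section{Critical behavior}\label{section:critical}

In this section, pivotal times refer to the measure $\sigma_1$ of Subsection \ref{subsection:growth}.

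\subsection{Survival probability}

For finite $A\subseteq G$ and $x\in A$, let
\[
h_t(A):=\E[\#\xi_t^A],\qquad\Delta_th(A,x):=h_t(A)-h_t(A\setminus\{x\}).
\]
Then $\Delta_th(A,x)$ is the expected number of sites that are reached at time $t$ from $(x,0)$ and from no other point of $A\times\{0\}$. In particular,
\begin{equation}\label{eqn:influence}
0\le\Delta_th(A,x)\le M(t),\qquad h_t(A)\le M(t)\,\#A.
\end{equation}

\begin{lem}\label{lem:ancestor}
There exists $c_1>0$ such that $\sum_{x\in A}\Delta_th(A,x)\ge c_1e^{rt}\#A$ for all finite $A\subseteq G$ and $t\ge0$.
\end{lem}

\begin{proof}
Suppose that $t\ge1$. If $0$ is a pivotal time for $(A;z,t)$, then $z$ is reached from the pivot only. By Proposition \ref{prop:pivot}, the sum is at least $\frac12p_1M(t-1)\#A\ge e^{rt}\#A/C_0$.

Suppose now that $t<1$, so that $e^{rt}\le\kappa$. With probability at least $e^{-1-2\lambda_+\#S}$, no clock attached to $x$ rings during $(0,1]$. In this case $(x,t)$ is reached from $(x,0)$ only.
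\end{proof}

\begin{prop}\label{prop:survival}
Let $\mathcal I(t):=\int_0^te^{-ru}\,du$. Then $\Prob_\lambda(\xi_t\ne\emptyset)\asymp(1+\mathcal I(t))^{-1}$ uniformly for $t\ge0$ and $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
The process is a non-explosive Markov chain on the finite subsets of $G$. Let $\rho(A,B)$ be its jump rates and let $\mathcal L$ be its generator. Every jump adds or removes one site. The total rate out of $A$ is at most $(1+\lambda\#S)\#A$, and each site of $A$ is removed at rate $1$. Since the population has moments of all orders, we can use Dynkin's formula
\[
\E\,\Phi(t,\xi_t)=\Phi(0,\{id\})+\int_0^t\E\big[(\partial_u+\mathcal L)\Phi(u,\xi_u)\big]\,du
\]
whenever $\Phi$ is $C^1$ in $u$ and both $\Phi$ and $\partial_u\Phi$ grow at most polynomially in $\#A$. Fix $t$, and write
\[
H(u,A):=h_{t-u}(A),\qquad J(u,A,B):=H(u,B)-H(u,A).
\]
The backward equation says that $\partial_uH=-\sum_B\rho(A,B)J$. By Display \ref{eqn:influence}, we have $|J|\le M(t-u)$ for every possible jump.

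For the lower bound we use the second moment, as in \cite{Swa09}. We have
\[
(\partial_u+\mathcal L)H^2=\sum_B\rho(A,B)J^2\le(1+\lambda\#S)\,\#A\,M(t-u)^2.
\]
Dynkin's formula and Proposition \ref{prop:pure} then give
\[
\E[(\#\xi_t)^2]\le M(t)^2+(1+\lambda_+\#S)\,C_0^3\,e^{2rt}\,\mathcal I(t).
\]
Since $\Prob(\xi_t\neq\emptyset)\ge M(t)^2/\E[(\#\xi_t)^2]$ and $M(t)\ge e^{rt}$, the lower bound follows.

For the upper bound, let $c_2:=c_1^2/(2C_0)$ and define
\[
\beta(u):=\Big(1+c_2\int_u^te^{r(t-v)}\,dv\Big)^{-1},\qquad\Phi(u,A):=1-e^{-\beta(u)H(u,A)}.
\]
Then $\beta'(u)=c_2\beta(u)^2e^{r(t-u)}$, and
\[
(\partial_u+\mathcal L)\Phi=e^{-\beta H}\Big(\beta'H-\sum_B\rho(A,B)\big(e^{-\beta J}-1+\beta J\big)\Big).
\]
Every term of the sum is non-negative. We keep only the recoveries, for which $J=-\Delta_{t-u}h(A,x)\le0$ and hence $e^{-\beta J}-1+\beta J\ge\beta^2J^2/2$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:ancestor}, the sum is at least
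\[
\frac{\beta^2}2\sum_{x\in A}\Delta_{t-u}h(A,x)^2\ge\frac{\beta^2}2c_1^2e^{2r(t-u)}\#A=\beta'\cdot C_0e^{r(t-u)}\#A\ge\beta'H.
\]
Therefore $\E\,\Phi(t,\xi_t)\le\Phi(0,\{id\})\le\beta(0)M(t)$. As $\Phi(t,A)=1-e^{-\#A}\ge1/2$ for non-empty $A$, we obtain
\[
\Prob(\xi_t\neq\emptyset)\le\frac{2C_0e^{rt}}{1+c_2e^{rt}\mathcal I(t)}\le\frac{2C_0}{c_2\,\mathcal I(t)}.
\]
Together with the trivial bound $\Prob(\xi_t\neq\emptyset)\le1$, this gives the upper bound.
\end{proof}

\subsection{Dependence on the infection rate}

\begin{prop}\label{prop:slope}
We have $r(\lambda')-r(\lambda)\asymp\lambda'-\lambda$ uniformly for $\lambda<\lambda'$ in $\Lambda$.
\end{prop}

\begin{proof}
Let $\phi(t):=e^{-r(\lambda)t}M_{\lambda'}(t)$. Display \ref{eqn:sprinkle} and Proposition \ref{prop:pure} give
\[
\phi(t)\le C_0+C_0\,\#S\,(\lambda'-\lambda)\int_0^t\phi(u)\,du.
\]
By Gr\"onwall's inequality, $r(\lambda')\le r(\lambda)+C_0\#S(\lambda'-\lambda)$.

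For the lower bound we argue as in Russo's formula. Fix $\lambda\in\Lambda$ and an integer $n\ge1$. Let $P_z$ be the number of pivotal times for $(\{id\};z,n)$, with $P_z=0$ if $z\notin\xi_n$. Corollary \ref{cor:pivot} with $\xi_s'=\xi_s$ gives
\[
\sum_z\E_\lambda[P_z]\ge\frac{p_1}2\sum_{s=0}^{n-1}M(s)M(n-s-1)\ge\frac{p_1}2\,n\,e^{r(n-1)}\ge\frac n{C_0^2}M_\lambda(n).
\]
By Observation \ref{obs:planted}, each pivotal time provides an arrow that is used by all infection paths from $(id,0)$ to $(z,n)$. Different times provide different arrows. For $\lambda''<\lambda$, the process with rate $\lambda''$ is obtained by keeping each arrow independently with probability $\lambda''/\lambda$. Hence
\[
M_\lambda(n)-M_{\lambda''}(n)\ge\sum_z\E_\lambda\big[1-(\lambda''/\lambda)^{P_z}\big].
\]
We divide by $\lambda-\lambda''$, let $\lambda''\uparrow\lambda$ and use Fatou's lemma. This shows that the non-decreasing function $\lambda\mapsto\log M_\lambda(n)$ has derivative at least $n/(C_0^2\lambda_+)$ at almost every point of $\Lambda$. Integrating, dividing by $n$ and letting $n\to\infty$, we conclude that $r(\lambda')-r(\lambda)\ge(\lambda'-\lambda)/(C_0^2\lambda_+)$.
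\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Since $\Lambda$ was arbitrary, Proposition \ref{prop:slope} shows that $r$ is strictly increasing and is bi-Lipschitz on compact intervals. The displayed estimate is Proposition \ref{prop:survival}.

Let $t\to\infty$ in that estimate. The probability of global survival is then $0$ if $r\le0$, and is comparable to $r/(1+r)$ if $r>0$. As $0<\lambda_g<\infty$ and $r$ is continuous, it follows that $r(\lambda_g)=0$, and hence that $|r(\lambda)|\asymp|\lambda-\lambda_g|$ near $\lambda_g$. This proves Items (1) and (2). For $\lambda<\lambda_g$, Proposition \ref{prop:pure} gives $\int_0^\infty M(t)\,dt\asymp1/|r|$, which proves Item (3).
\end{proof}

\section{Weak survival}\label{section:weak}

It remains to combine the spectral gap with the continuity of the growth rate.

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Choose $\Lambda$ containing $\lambda_g$ in its interior, and let $C$ and $c$ be given by Theorem \ref{thm:gap}. By Theorem \ref{thm:critical}, there exists $\lambda_*\in\Lambda$ with $\lambda_*>\lambda_g$ and $r(\lambda_*)\le c/2$. By monotonicity in $\lambda$, it suffices to consider $\lambda=\lambda_*$. Then $\|T_t\|\le Ce^{-ct/2}$ for all $t$.

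Let $v:=c/(2\log(1+\#S))$, and let $B_n$ be the ball of radius $vn$ about $id$ in the Cayley graph. Then $\#B_n\le e^{cn/2}$. Inequality \ref{eqn:CS} with $A=\{id\}$ gives
\[
\E[\#(\xi_n\cap B_n)]\le\|T_n\|\sqrt{\#B_n}\le Ce^{-cn/4}.
\]
Suppose that $\xi_t$ meets $B_n$ at some time $t\in[n-1,n]$, and consider an infected site of $B_n$ at the first such time. By the strong Markov property, this site stays infected until time $n$ with conditional probability at least $e^{-1}$. Hence
\[
\Prob\big(\xi_t\cap B_n\neq\emptyset\textrm{ for some }t\in[n-1,n]\big)\le Ce^{1-cn/4}.
\]
By the Borel--Cantelli lemma, almost surely $\xi_t$ avoids the ball of radius $vt$ about $id$ for all large $t$. In particular, local survival has probability $0$ at $\lambda_*$, and $\lambda_\ell\ge\lambda_*>\lambda_g$.
\end{proof}

\end{document}
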